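\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\cS{\mathcal S}
\def\cF{\mathcal F}
\def\cL{\mathcal L}
\def\cU{\mathcal U}
\def\cZ{\mathcal Z}
\def\sH{\mathsf H_0}
\def\sC{\mathsf C}
\def\sg{\mathsf g}
\def\e{\varepsilon}
\def\up{\uparrow}
\def\dn{\downarrow}
\def\bra{\langle}
\def\ket{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Kondo effect at arbitrary coupling]
{Infrared screening of a magnetic impurity and the Kondo effect at arbitrary coupling}
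\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a spin-$\frac12$ impurity in an infinite Fermi gas, described by the Kondo
Hamiltonian with antiferromagnetic exchange $J>0$, or by the symmetric Anderson Hamiltonian with
repulsion $U>0$. The band is particle-hole symmetric, and its density of states is continuous
and positive at the Fermi energy. For {\em all} $J$ and $U$, we prove that the
imaginary time autocorrelation of the impurity spin is bounded by a negative power of time,
{\em uniformly} in the temperature. Hence the susceptibility has no Curie term, and the
impurity is completely screened at zero temperature. For the Anderson model in the wide band
limit, and again for all $U$, we prove that the susceptibility stays bounded, and that the
autocorrelation has the Fermi liquid decay $t^{-2}$.
The interaction is marginal, and we do not construct its renormalization group flow.
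Instead, we combine an exact sum rule for the insertion of a fermion with a
bound on the effective coupling that holds on all scales.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper proves that a magnetic impurity in a metal loses its moment at zero temperature,
however weak its antiferromagnetic coupling to the conduction electrons may be.
This phenomenon is known as the Kondo effect.

We treat the two standard Hamiltonians. In the Kondo model \cite{kondo}, a spin $\vec S$ is
coupled to the electron spin at one site by an exchange interaction $J>0$. In the Anderson model
\cite{and}, the impurity is an orbital in which two electrons repel with energy $U>0$.
The inverse temperature $\beta$ acts as an infrared regularization. We ask for bounds,
uniform in $\beta$, on
\[
  \cS(t)=\bra S^z(t)S^z\ket
  \qquad\text{and}\qquad
  \chi(\beta)=\int_0^\beta\cS(t)\,dt\,,
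\]
the autocorrelation in imaginary time and the local susceptibility. A free spin obeys the Curie
law $\chi=\beta/4$. For both models and all couplings, we show that
\begin{equation}\label{eq:intro1}
  \cS(t)\le C(1+t)^{-\theta}\,,\qquad 0\le t\le\beta/2\,,
\end{equation}
with an explicit $\theta>0$. In particular, $\chi(\beta)/\beta\to0$. For the Anderson model in the
wide band limit, we obtain the sharp statement
\begin{equation}\label{eq:intro2}
  c(1+t)^{-2}\le\cS(t)\le C(1+t)^{-2}\,,\qquad \sup_\beta\chi(\beta)<\infty\,.
\end{equation}

The exchange interaction scales like the free Hamiltonian, and is {\em marginally relevant}
for $J>0$. Its perturbation series has logarithmic infrared divergences \cite{kondo}, and
Hartree--Fock theory predicts a local moment for large $U$ \cite{and}.
The accepted picture, in which the moment is always screened and a Fermi liquid forms, rests on
scaling arguments \cite{ayh,noz}, on the numerical renormalization group \cite{wil,kww}, and on
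the Bethe ansatz for models with linear dispersion \cite{andrei,tw}. These methods do not give
a mathematical proof.

The closest mathematical work known to us is that of Benfatto, Gallavotti and Jauslin \cite{bgj},
who exhibit the Kondo effect in a {\em hierarchical} version of the model, for which the flow
is finite dimensional. Lieb's reflection positivity \cite{lieb} determines the total spin of the
ground state in finite systems of this kind. It does not exclude a Curie law, because the
volume is sent to infinity before the temperature is sent to zero.
The Ohmic spin-boson model, which is formally related to an anisotropic Kondo model, was analyzed
in \cite{sd} through the Ising chain with inverse square interaction; for the latter, see
\cite{accn} and the recent work \cite{bha}. To our knowledge, the absence of a Curie term
has not been proved before in either of the two fermionic models at small $J$ or large $U$.

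Our strategy resembles Chen's treatment of a marginal interaction in non-relativistic QED
\cite{chen}. There, exact sum rules express the emission of a soft photon through quantities of
lower order. The marginal coupling that remains is bounded on each scale by an identity which refers
back to the original Hamiltonian, so that no errors are summed over scales.
We use none of the theorems of \cite{chen}, but both steps have analogues here. Lemma \ref{lm:sumrule}
is a sum rule for the insertion of a fermion, and Proposition \ref{prop:unif} bounds the
effective coupling on all scales. In the Kondo problem the coupling grows, and the two steps
work against each other. The sum rule shows that a surviving moment would enhance the scattering
of soft electrons by a power of the scale, and the uniform bound forbids this.

That the Kondo logarithms conflict with unitarity is an old observation \cite{nag,suhl}.
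We turn it into an inequality by means of positivity. The absence of signs in the chain
representation is known from Monte Carlo theory \cite{yoo}, and our comparison functions are
modeled on the solution of the X-ray edge problem \cite{nd}. The Ising representation behind
\eqref{eq:intro2} is a rigorous form of the kink gas of \cite{ayh,hal}, and the passage from slow to
summable decay follows Simon and Lieb \cite{sim,lieb2}.

\subsubsection*{Notations}
We write $\T=\R/\beta\Z$, and $|s|_\beta$ for the distance from $s$ to $\beta\Z$.
A function is {\em antiperiodic} if it changes sign under $s\mapsto s+\beta$. Convolutions are
taken over one period. Positive constants $C,c$ never depend on $\beta$ or $t$, except in the proof of
Lemma \ref{lm:ising}, where $\beta$ is fixed.

\section{Definition of the Model}\label{sec:model}

The Fermi gas enters only through the spectral measure $\rho$ of the one-particle Hamiltonian in
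the orbital which carries the interaction.

\begin{hypothesis}\label{hyp}
$\rho$ is an even probability measure on $\R$. Near $0$ it has a density, which is continuous at
$0$ with value $\rho_0>0$.
\end{hypothesis}

We first take an even measure $\rho=\sum_jv_j^2\delta_{e_j}$ of finite support, with $v_j>0$.
Given fermion operators $a_{j\nu}$, $\nu\in\{\up,\dn\}$, let
\begin{gather*}
  H_0=\sum_{j,\nu}e_j\,a^*_{j\nu}a_{j\nu}\,,\qquad f_\nu=\sum_jv_ja_{j\nu}\,,
  \qquad n_\nu=f_\nu^*f_\nu\,,\\
  s^z=\tfrac12(n_\up-n_\dn)\,,\qquad s^+=f_\up^*f_\dn\,,\qquad s^-=f_\dn^*f_\up\,.
\end{gather*}
The Hamiltonian is $H=H_0+V$. In the {\em Kondo model}, $\vec S$ is a spin $\frac12$ on an
additional factor $\C^2$, and
\[
  V=J\,\vec S\cdot\vec s=J\big(S^zs^z+\tfrac12S^+s^-+\tfrac12S^-s^+\big)\,,\qquad J>0\,.
\]
In the {\em Anderson model}, we put $\vec S=\vec s$ and
\[
  V=U\big(n_\up-\tfrac12\big)\big(n_\dn-\tfrac12\big)\,,\qquad U>0\,.
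\]
For $0\le t\le\beta$, let
$\bra A(t)B\ket=\Tr(e^{-(\beta-t)H}Ae^{-tH}B)/\Tr e^{-\beta H}$.
The free propagator is the antiperiodic function given by
\[
  G(t)=\int\frac{e^{-et}}{1+e^{-\beta e}}\,\rho(de)\,,\qquad 0<t<\beta\,.
\]
It is odd, and $G(0\pm)=\pm\frac12$.

The thermodynamic limit is obtained by letting finitely supported even measures converge weakly to a
measure $\rho$ as in Hypothesis \ref{hyp}. The $n$-th term of the Dyson series in $V$ is
$O((\beta\|V\|)^n/n!)$ by H\"older's inequality. By Wick's theorem, it is an integral of a polynomial
in values of $G$. Therefore, all correlation functions of $\vec S,f_\nu,f_\nu^*$ converge, and
the limits depend only on $\rho$. From now on, $\cS$ and $\chi$ refer to this limit.
We have $0\le\cS(t)=\cS(\beta-t)\le\frac14$.

For $0<t\le\beta/2$, the integrand in $G(t)$ is at most $e^{-|e|t}$, and it is at least
$\frac12e^{-et}$ when $e\ge0$. Hence Hypothesis \ref{hyp} gives
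\begin{equation}\label{eq:G}
  \frac{c}{1+|t|_\beta}\le G(t)\le\frac{C}{1+|t|_\beta}\,,\qquad 0<t<\beta\,.
\end{equation}
Likewise,
\begin{equation}\label{eq:gamma}
  \gamma(\omega):=\int\frac{\omega}{\omega^2+e^2}\,\rho(de)
  \qquad\text{satisfies}\qquad c\le\gamma(\omega)\le C\quad(0<\omega\le1)\,.
\end{equation}

The hypothesis covers the Kondo model on $\Z$ and on $\Z^3$ with nearest neighbor hopping at half
filling, as well as the flat band. In the Anderson model, $\rho$ is the spectral measure of the impurity
orbital at $U=0$. The {\em wide band limit}, with constant hybridization $\Gamma>0$, is the case
\begin{equation}\label{eq:lor}
  \rho(de)=\frac1\pi\,\frac{\Gamma\,de}{e^2+\Gamma^2}\,,\qquad
  \gamma(\omega)=\frac1{\omega+\Gamma}\,.
\end{equation}

\section{Main Theorem}

We define
\[
  \theta_*=\frac4\pi\arctan\kappa\,,\qquad
  \kappa=\begin{cases}\pi\rho_0J/4&\text{in the Kondo model,}\\
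  2/(\pi\rho_0U)&\text{in the Anderson model.}\end{cases}
\]

\begin{theorem}\label{thm:main}
Assume Hypothesis \ref{hyp}. The following hold with constants independent of $\beta$.
\begin{itemize}
\item \underline{A.} In the Kondo model, for every $J>0$ and every $0<\theta<\theta_*$,
\begin{equation}\label{eq:main}
  \cS(t)\le C(1+t)^{-\theta}\,,\qquad 0\le t\le\beta/2\,.
\end{equation}
\item \underline{B.} In the Anderson model, \eqref{eq:main} holds for every $U>0$ and every
$0<\theta<\theta_*$.
\item \underline{C.} In both models, the impurity is completely screened:
\[
  \chi(\beta)/\beta\le C\beta^{-\theta}\qquad\text{for every }0<\theta<\min\{1,\theta_*\}\,.
\]
If $\kappa>1$, then $\sup_\beta\chi(\beta)<\infty$.
\item \underline{D.} In the Anderson model with the wide band \eqref{eq:lor}, for all $U,\Gamma>0$,
\[
  c(1+t)^{-2}\le\cS(t)\le C(1+t)^{-2}\,,\qquad 0\le t\le\beta/2\,.
\]
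In particular, $\sup_\beta\chi(\beta)<\infty$.
\end{itemize}
\end{theorem}

\subsection{Remarks}\mbox{}

{\em (1)} The two values of $\kappa$ agree under the Schrieffer--Wolff correspondence \cite{sw}.
For small $J$, we have $\theta_*=\rho_0J+O(J^3)$, the rate at which the spin flip coupling initially
grows in the scaling theory of \cite{ayh}.

{\em (2)} The conditions $J>0$ and $\rho_0>0$ are not expected to be removable. A free moment is
predicted for ferromagnetic exchange \cite{ayh}, and for weak coupling to a band with a pseudogap
\cite{wf}. The evenness of $\rho$ is essential for our method.

{\em (3)} One expects the conclusions of {\em D} in both models and for all bands. We do not
prove this. For $\kappa\le1$, outside the setting of {\em D}, we exclude the Curie law but not a
slower divergence of $\chi$. We also do not determine the Kondo temperature.

\section{Positivity and symmetries}

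\subsection{Rotation and particle-hole invariance}

Since $H$ is invariant under spin rotations,
\begin{equation}\label{eq:su2}
  \bra S^+(t)S^-\ket=\bra S^-(t)S^+\ket=2\,\cS(t)\,.
\end{equation}
Let $\rho$ have finite support. Let $\cF$ be the Fock space of one spinless copy of the gas, with
operators $a_j$, $\sH$, $f$, $n=f^*f$, and parity $P$. As $\rho$ is even, a particle-hole
transformation of the down spins identifies the electronic Hilbert space with $\cF\otimes\cF$, so that
\[
  H_0=\sH\otimes1+1\otimes\sH\,,\qquad f_\up=f\otimes1\,,\qquad f_\dn=P\otimes f^*\,.
\]
Writing $n_1=n\otimes1$ and $n_2=1\otimes n$, we have $s^z=\frac12(n_1+n_2-1)$ and
$s^-=Pf\otimes f$. The Anderson interaction becomes
\begin{equation}\label{eq:VA}
  V=-U\big(n_1-\tfrac12\big)\big(n_2-\tfrac12\big)\,.
\end{equation}
In the Kondo model, let $\sigma=2S^z$, $\Pi=\sigma\otimes P\otimes1$, and
$B=S^+\otimes f\otimes f$. Then $S^+s^-=\Pi B$, so that
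\begin{equation}\label{eq:VK}
  V=\tfrac J4\,\sigma\,(n_1+n_2-1)+\tfrac J2\,\Pi\,(B+B^*)\,.
\end{equation}
The involution $\Pi$ commutes with $H_0$, $\sigma$, $n_1$, $n_2$, and $B$.

\subsection{Positivity}

A {\em word} $W$ is a finite subset of $\T$ whose points are marked as creation or annihilation
points, with equally many of each kind. For a bounded real function $h$ on $\T$, let $\cU$ solve
\[
  \partial_s\,\cU(s,r)=-\big(\sH+h(s)(n-\tfrac12)\big)\,\cU(s,r)\,,\qquad\cU(r,r)=1\,.
\]
If $r<w_1<\dots<w_k<r+\beta$ represent the points of $W$, we put
\[
  [W]_h=\frac{\Tr\big(\cU(r+\beta,w_k)f^\sharp\cdots\cU(w_2,w_1)f^\sharp\,\cU(w_1,r)\big)}
  {\Tr e^{-\beta\sH}}\,,
\]
where $f^\sharp=f^*$ at creation points, and $f^\sharp=f$ at annihilation points.
No fermionic sign is included, and $[W]_h$ does not depend on $r$.
By the argument of Section \ref{sec:model}, $[W]_h\le e^{\beta\|h\|_\infty/2}$, and $[W]_h$ converges in the
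thermodynamic limit, uniformly for $h$ in bounded subsets of $L^\infty$.

\begin{lemma}\label{lm:pos}
If $\rho$ has finite support, there is an orthonormal basis of $\cF$ in which $n$ is diagonal,
and $-\sH$, $f$, $f^*$ have nonnegative entries. Consequently, also in the thermodynamic limit,
\begin{equation}\label{eq:pos}
  0\le[W]_h\le e^{\frac12\int_\T|h-h'|}\,[W]_{h'}\,,
  \qquad[\emptyset]_h\ge e^{-\beta\|h\|_\infty/2}\,.
\end{equation}
\end{lemma}

\begin{proof}
In the basis of orthonormal polynomials of $\rho$, the one-particle Hamiltonian is a Jacobi
matrix, and $v$ is the first basis vector. The diagonal vanishes since $\rho$ is even. Alternating the
signs of the basis vectors makes the off-diagonal entries negative. Thus $\sH$ describes nearest
neighbor hopping on an open chain, and $f$ acts on its first site. In the occupation number basis,
ordered along the chain, none of the three operators produces a Jordan--Wigner sign.
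Expanding in $\sH$ writes $[W]_h$ as the integral of $\exp(-\int h\,(n-\frac12))$ against a positive
measure on occupation histories which does not depend on $h$. This gives \eqref{eq:pos}.
\end{proof}

\subsection{A sum rule for the insertion of a fermion}

Fix $0<t<\beta$ and a word $W$ which avoids $0$ and $t$. We represent $\T$ by $(t-\beta,t]$.
Let $W_{t,s}$ be $W$ with an additional annihilation point at $t$ and an additional creation point at $s$.
Let $N(s)$ be the number of points of $W$ in $(s,t)$, and define
\begin{equation}\label{eq:X}
  X(s)=(-1)^{N(s)}\,[W_{t,s}]_h\,,\qquad t-\beta<s<t\,,\quad s\notin W\,.
\end{equation}
By Lemma \ref{lm:pos}, the sign of $X$ is known. The following Schwinger--Dyson identity relates $X$
to the amplitude without the extra fermion.

\begin{lemma}\label{lm:sumrule}
Let $m\in\R$, let $g$ be bounded and antiperiodic, and let $\varphi=mG+G*g$. Then
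\begin{equation}\label{eq:sumrule}
  \varphi(t)\,[W]_h=m\,X(0)+\int_{t-\beta}^tX\,(g+h\varphi)\,ds
  +\sum_x\big(X(x+)-X(x-)\big)\varphi(x)\,,
\end{equation}
where $x$ runs over the annihilation points of $W$.
\end{lemma}

\begin{proof}
Let $\rho$ have finite support. Define $X_j(s)$ as in \eqref{eq:X}, with $a_j^*$ in place of $f^*$ at
the point $s$, so that $X=\sum_jv_jX_j$. Between the points of $W$,
\[
  X_j'=e_jX_j+v_j\,hX\,.
\]
We now use $\{f^*,a_j^*\}=0$ and $\{f,a_j^*\}=v_j$. The function $X_j$ is continuous at creation points.
At an annihilation point, $X_j(x-)-X_j(x+)=v_jb_x$. Here $b_x$ is, up to a sign, the amplitude of $W$ with
$x$ moved to $t$, and does not depend on $j$. By cyclicity of the trace,
$X_j(t-)+X_j((t-\beta)+)=v_j[W]_h$.

The antiperiodic function $G_j(r)=e^{-e_jr}/(1+e^{-\beta e_j})$, $0<r<\beta$, satisfies
$(\partial_s-e_j)G_j(r-s)=-\delta(r-s)$. Solving for $X_j$ and summing against $v_j$, we find
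\[
  X(s)=[W]_h\,G(t-s)+\sum_xb_x\,G(x-s)-\int_{t-\beta}^tX(r)h(r)G(r-s)\,dr\,.
\]
This identity passes to the thermodynamic limit by dominated convergence. Comparing jumps gives
$b_x=X(x-)-X(x+)$. It remains to integrate against $m\,\delta_0(ds)+g(s)\,ds$.
\end{proof}

\subsection{Organization of the proof}

\begin{itemize}
\item In Section \ref{sec:unif}, we bound the effective coupling uniformly in the scale.
This shows that two fermionic correlation functions are $O(1/t)$.
\item In Section \ref{sec:comp}, we construct the functions $g$ to be inserted in \eqref{eq:sumrule}.
\item In Section \ref{sec:ABC}, the sum rule shows that $\cS(t)$ exceeds one of these correlation
functions by at most a factor $Ct^{1-\theta}$. This proves {\em A}, {\em B}, and {\em C}.
\item In Section \ref{sec:D}, we show that the wide band model is a limit of Ising ferromagnets,
and deduce {\em D} from {\em B}.
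\end{itemize}

\section{Uniform bounds on the effective coupling}\label{sec:unif}

Let $O_\nu=[f_\nu,V]$. The effective coupling on the energy scale $\omega$ is the scattering
amplitude $T$ defined in the proof below.

\begin{proposition}\label{prop:unif}
In both models, for $1\le t\le\beta/2$ and a constant $C$ depending only on $\rho$,
\[
  \bra f_\nu(t)f_\nu^*\ket\le\frac Ct\,,\qquad\bra O_\nu(t)O_\nu^*\ket\le\frac Ct\,.
\]
\end{proposition}

\begin{proof}
We work with a measure of finite support, and omit $\nu$. Equip the operators with the scalar product
$(A,A')=\bra A^*A'+A'A^*\ket$, and let $\|\cdot\|$ denote its norm. The map $\cL A=[A,H]$ is selfadjoint,
and $\iota\psi=\sum_j\psi_ja_j$ is an isometry with $\iota v=f$. Since $V$ is even in the fermions and contains only
the orbital $v$, we have $[a_j,V]=v_jO$. With $e=\diag(e_j)$, this means that
\begin{equation}\label{eq:eom}
  \cL\,\iota\psi=\iota\,e\psi+\bra v,\psi\ket\,O\,.
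\end{equation}
Let $z=i\omega$ with $\omega>0$, and put $\gamma=\gamma(\omega)$, $w=(e-z)^{-1}v$, and
$\bar w=(e-\bar z)^{-1}v$. Then $\bra v,w\ket=i\gamma$ and $\|w\|^2=\|\bar w\|^2=\gamma/\omega$.
By \eqref{eq:eom}, the operator $\iota^*(\cL-z)^{-1}\iota-(e-z)^{-1}$ vanishes on $\bar w^\perp$, and
its adjoint vanishes on $w^\perp$. It therefore equals $T\,|w\ket\bra\bar w|$ for a number $T$.
Its norm is at most $2/\omega$, so that
\begin{equation}\label{eq:unitarity}
  \gamma\,|T|\le2\qquad\text{for all }\omega>0\,.
\end{equation}
Hence $(f,(\cL-z)^{-1}f)=i\gamma-T\gamma^2$ has modulus at most $3\gamma$. Taking the imaginary part gives
$\|(\cL-z)^{-1}f\|^2\le3\gamma/\omega$. Applying \eqref{eq:eom} to $\psi=w$, we also find
\[
  i\gamma\,(\cL-z)^{-1}O=\iota w-(\cL-z)^{-1}f\,,\qquad\text{so}\qquad
  \|(\cL-z)^{-1}O\|^2\le\frac8{\gamma\omega}\,.
\]
Let $\mu_A$ be the spectral measure of $\cL$ in the vector $A$. Expanding in eigenvectors of $H$, and using
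$e^{-x}\le(1+x^2)^{-1}$ for $x\ge0$, we get for $t\le\beta/2$
\[
  \bra A(t)A^*\ket=\int\frac{e^{-\lambda t}}{1+e^{-\beta\lambda}}\,d\mu_A
  \le\int e^{-|\lambda|t}\,d\mu_A\le t^{-2}\,\|(\cL-i/t)^{-1}A\|^2\,.
\]
Thus the two correlation functions are bounded by $3\gamma(1/t)/t$ and $8/(t\gamma(1/t))$, respectively.
We pass to the thermodynamic limit and use \eqref{eq:gamma}.
\end{proof}

\section{Comparison functions}\label{sec:comp}

\begin{lemma}\label{lm:comp}
Let $a,b>0$ with $a+b=1$, and let $0<\eta<1$. There are $R\ge1$ and $C$, depending only on
$\rho,a,\eta$, such that for $2R\le t\le\beta/2$ there is a smooth antiperiodic function
$\Psi=|\Psi|e^{i\alpha}$ with the following properties.
\begin{itemize}
\item[(i)] $|G*\re\Psi-\pi\rho_0\im\Psi|\le\eta\,|\Psi|$ everywhere.
\item[(ii)] The phase $\alpha$ is increasing, with $\alpha(t)=\frac\pi2$ and $\alpha(s+\beta)=\alpha(s)+\pi$.
Moreover,
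\[
  |\alpha-\tfrac{\pi a}2|\le\eta\ \text{ on }[R,t-R]\,,\qquad
  |\alpha+\tfrac{\pi a}2|\le\eta\ \text{ on }[t-\beta+R,-R]\,.
\]
\item[(iii)] $|G|\le C|\Psi|$ everywhere, $|\Psi|\le C$ on $[-R,R]$, and
$C^{-1}\le t^{a-b}\,|\Psi(t)|\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
We choose $y\ge1$ below, and put $R=2y/\eta$. For $\im z\ge0$, let
\[
  \Psi(z)=\mathrm{const}\cdot\Big(\sin\frac{\pi(z+iy)}\beta\Big)^{-a}
  \Big(\sin\frac{\pi(z+iy-t)}\beta\Big)^{-b}\,,
\]
with holomorphic branches. The constant is fixed by $|\Psi(0)|=1$ and $\Psi(t)\in i\R_+$.

We use $|\sin(x+ix')|^2=\sin^2x+\sinh^2x'$. It shows that $|\sin(\pi(s+iy')/\beta)|$ is comparable to
$(|s|_\beta+y')/\beta$ for $0<y'\le2\beta$, and to $e^{\pi y'/\beta}$ for $y'\ge\beta$. Hence, for real $s$
and up to absolute constants, $|\Psi(s)|$ equals
\[
  \Big(\frac y{y+|s|_\beta}\Big)^a\Big(\frac t{y+|s-t|_\beta}\Big)^b\,.
\]
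Together with \eqref{eq:G}, this gives (iii).

Let $\vartheta(s)$ be the continuous branch of $\arctan(\tan(\pi s/\beta)\coth(\pi y/\beta))$ with
$\vartheta(0)=0$. It is odd and increasing, $\vartheta(s+\beta)=\vartheta(s)+\pi$, and
$|\vartheta(s)-\frac\pi2|\le y/|s|_\beta$ for $0<s<\beta$. The argument of $\sin(\pi(s+iy)/\beta)$ is
$\frac\pi2-\vartheta(s)$. Therefore
\[
  \alpha(s)=\tfrac\pi2+a\big(\vartheta(s)-\vartheta(t)\big)+b\,\vartheta(s-t)\,,
\]
and (ii) follows.

It remains to prove (i). Since $a+b=1$, the function $\Psi$ is an absolutely convergent series in $e^{i\omega z}$ with
$\omega\in\frac\pi\beta\{1,3,5,\dots\}$. Convolution with $G$ multiplies $e^{i\omega s}$ by $-i\gamma(\omega)$.
Moreover,
\[
  \gamma(\omega)=\int_0^\infty\omega^2e^{-\omega r}F(r)\,dr\,,\qquad
  F(r)=\int\frac{1-\cos er}{e^2}\,\rho(de)\,.
\]
As $\int_0^\infty\omega^2e^{-\omega r}r\,dr=1$, we obtain
\begin{equation}\label{eq:err}
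  i\,(G*\Psi)(s)-\pi\rho_0\Psi(s)=\int_0^\infty\big(F(r)-\pi\rho_0r\big)\,\partial_r^2\Psi(s+ir)\,dr\,.
\end{equation}
By Hypothesis \ref{hyp} and Fej\'er's theorem, for every $\eta'>0$ there is $C'$ such that
$|F(r)-\pi\rho_0r|\le\eta'r+C'$ for all $r\ge0$.

Let $\delta=y+\min\{|s|_\beta,|s-t|_\beta\}$ and $p=\min\{a,b\}$. At the point $s+ir$, the above bounds on the sine give
\begin{align*}
  |\Psi''/\Psi|&\le C(\delta+r)^{-2}\,,&|\Psi|&\le C|\Psi(s)|\,\delta^p(\delta+r)^{-p}&&(r\le\beta)\,,\\
  |\Psi''/\Psi|&\le C\beta^{-2}\,,&|\Psi|&\le C|\Psi(s)|\,(\delta/\beta)^pe^{-\pi r/\beta}&&(r\ge\beta)\,,
\end{align*}
with absolute constants. In both cases, $|\Psi''(s+ir)|\le C|\Psi(s)|\,\delta^p(\delta+r)^{-2-p}$.
Thus the modulus of \eqref{eq:err} is at most $C(\eta'/p+C'/y)|\Psi(s)|$. We choose first $\eta'$, and then $y$, so that
this is at most $\eta|\Psi(s)|$. The imaginary part of \eqref{eq:err} gives (i).
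\end{proof}

\section{Proof of Theorem \ref{thm:main}, parts A--C}\label{sec:ABC}

Since $\cS\le\frac14$, it suffices to prove \eqref{eq:main} for $2R\le t\le\beta/2$, with $R$ as in
Lemma \ref{lm:comp}. We write $\cZ=\Tr e^{-\beta H}/(\Tr e^{-\beta\sH})^2$.

\subsection{The Kondo model}

Let $u=J/4$ and $b=\theta/2$. The assumption $\theta<\theta_*$ means that $\tan\frac{\pi b}2<\pi\rho_0u$.

{\em Step 1: Expansion in spin flips.}
Let $A=S^+f_\up=S^+\otimes f\otimes1$. We expand in the last term of \eqref{eq:VK}, so that each vertex
is $-\frac J2\Pi B$ or $-\frac J2\Pi B^*$. The terms of $\bra S^+(t)S^-\ket$ and of $\bra A(t)A^*\ket$ are labeled by paths
$\sigma:\T\to\{\pm1\}$ which jump down at $0$ and up at $t$. Let $W$ be the set of the other jumps of
$\sigma$, where upward jumps are annihilation points and downward jumps are creation points. Let $h=u\sigma$.
Each of the two arcs between $0$ and $t$ contains an even number of vertices, so the factors $-\Pi$ cancel.
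The trace over $\cF\otimes\cF$ factorizes, and we get
\begin{equation}\label{eq:expand}
  \cZ\,\bra S^+(t)S^-\ket=\int[W]_h^2\,d\sigma\,,\qquad
  \cZ\,\bra A(t)A^*\ket=\int[W]_h\,[W_{t,0}]_h\,d\sigma\,.
\end{equation}
Here $d\sigma$ is $(J/2)^{|W|}$ times Lebesgue measure on the ordered jump times, summed over their number.
Both formulas pass to the thermodynamic limit by dominated convergence.

Next, we compute
\[
  \tfrac2J\,O_\dn=S^+f_\up-S^zf_\dn=A-\tfrac12\,\Pi A'\,,\qquad A'=1\otimes1\otimes f^*\,.
\]
The involution $\Pi$ commutes with $A$ and $A'$. Expand $\bra O_\dn(t)O_\dn^*\ket$ in the same way.
The terms with $A,A^*$ or with $A',A'^*$ have an even number of vertices. The mixed terms have an
odd number of vertices, and one additional factor $-\Pi$. Hence all terms are nonnegative by Lemma
\ref{lm:pos}, and Proposition \ref{prop:unif} gives
\begin{equation}\label{eq:Abound}
  \bra A(t)A^*\ket\le\frac4{J^2}\,\bra O_\dn(t)O_\dn^*\ket\le\frac Ct\,.
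\end{equation}

{\em Step 2: Choice of $g$.}
Take $\Psi$ from Lemma \ref{lm:comp} with $a=1-b$, and let $g=\re\Psi$. On $[R,\beta-R]$, we have
$|\alpha-\frac\pi2|\le\frac{\pi b}2+\eta$ by (ii). Hence, on this interval and for small $\eta$,
\[
  |g|\le\sin(\tfrac{\pi b}2+\eta)\,|\Psi|\,,\qquad
  G*g\ge\big(\pi\rho_0\cos(\tfrac{\pi b}2+\eta)-\eta\big)|\Psi|\,.
\]
We fix $\eta$ so small that these imply $|g|\le u\,G*g$. On the rest of $(0,\beta)$, the functions $g$ and $G*g$
are bounded by a constant, while $G\ge c/(1+R)$. Since $G>0$ on all of $(0,\beta)$, there is a constant
$m>0$ such that $\varphi=mG+G*g$ satisfies
\begin{equation}\label{eq:sub}
  |g|\le u\,\varphi\ \text{ on }(0,\beta)\,,\qquad\varphi(t)\ge c\,t^{b-a}=c\,t^{\theta-1}\,.
\end{equation}

{\em Step 3: The sum rule.}
Let $\zeta=+1$ on $(0,t)$ and $\zeta=-1$ on $(t-\beta,0)$. By \eqref{eq:sub} and antiperiodicity,
$\varphi=\zeta|\varphi|$. Fix a path $\sigma$ as in Step 1. Since $\sigma(t-)=-1$, and since the jump at $0$ is
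not counted in $N(s)$, we have $(-1)^{N(s)}=-\zeta(s)\sigma(s)$. Thus
\[
  X=-\zeta\,\sigma\,|X|\,,\qquad X(0)=[W_{t,0}]_h\,.
\]
It follows that
\[
  X\,(g+h\varphi)=Xg-u\,|X|\,|\varphi|\le0\,.
\]
At an annihilation point $x$, the path $\sigma$ jumps up. Therefore
\[
  \big(X(x+)-X(x-)\big)\varphi(x)=-\big(|X(x+)|+|X(x-)|\big)\,|\varphi(x)|\le0\,.
\]
Now \eqref{eq:sumrule} gives $\varphi(t)[W]_h\le m\,[W_{t,0}]_h$ for every path. We multiply by $[W]_h\ge0$ and
integrate. By \eqref{eq:su2}, \eqref{eq:expand}, \eqref{eq:Abound}, and \eqref{eq:sub},
\[
  2\,\cS(t)\le\frac m{\varphi(t)}\,\bra A(t)A^*\ket\le C\,t^{-\theta}\,.
\]
This proves {\em A}.

\subsection{The Anderson model}

Let $u=U/2$ and $a=\theta/2$, so that $\pi\rho_0u\tan\frac{\pi a}2<1$. We first show that
\begin{equation}\label{eq:super}
  [\emptyset_{t,0}]_h\le C\,t^{1-\theta}\,[\emptyset]_h\qquad\text{whenever }\|h\|_\infty\le u\,.
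\end{equation}
By \eqref{eq:pos}, we may assume that $h$ vanishes within distance $R$ of $0$ and of $t$. This changes $C$ by a
factor of at most $e^{4uR}$.

Take $\Psi$ from Lemma \ref{lm:comp}, let $g=\re\Psi$, and choose a constant $m>0$ with
$m|G|\le\eta|\Psi|$. Let $\varphi=mG+G*g$. By (ii), $g\ge0$ on $(t-\beta,t)$, and
$|\alpha|\le\frac{\pi a}2+\eta$ wherever $h\ne0$ in this interval. At such points, for small $\eta$,
\[
  g\ge\cos(\tfrac{\pi a}2+\eta)\,|\Psi|\,,\qquad
  |\varphi|\le\big(\pi\rho_0\sin(\tfrac{\pi a}2+\eta)+2\eta\big)|\Psi|\,.
\]
Hence $g+h\varphi\ge0$ on $(t-\beta,t)$ if $\eta$ is small enough. For the empty word, $X\ge0$, and the sum
in \eqref{eq:sumrule} is absent. Therefore $m\,[\emptyset_{t,0}]_h\le\varphi(t)[\emptyset]_h$. Since
$\varphi(t)\le Ct^{b-a}=Ct^{1-\theta}$, this proves \eqref{eq:super}.

For fixed $\beta$ and $t$, the convergence of the amplitudes is uniform in $h$. So \eqref{eq:super} holds with $2C$ in place of $C$
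for all approximating measures that are sufficiently close to $\rho$. For such a measure, we expand in
$\sH\otimes1$. By Lemma \ref{lm:pos}, this produces a positive measure $\mu$ on the occupation histories
of the first copy, with $f^*$ inserted at $0$ and $f$ at $t$. By \eqref{eq:VA}, the second copy
moves in the potential $h=-U(n_1-\frac12)$, and $|h|=u$. The parity $P\otimes1$ commutes with $H$, so that the
two factors $P$ in $s^-$ and $s^+$ cancel. We obtain
\[
  \cZ\,\bra s^-(t)s^+\ket=\int[\emptyset_{t,0}]_h\,d\mu\,,\qquad
  \cZ\,\bra f_\up(t)f_\up^*\ket=\int[\emptyset]_h\,d\mu\,.
\]
In the thermodynamic limit, \eqref{eq:su2} and Proposition \ref{prop:unif} yield
\[
  2\,\cS(t)\le C\,t^{1-\theta}\,\bra f_\up(t)f_\up^*\ket\le C\,t^{-\theta}\,.
\]
This proves {\em B}. Part {\em C} follows by integration, since $\chi=2\int_0^{\beta/2}\cS\,dt$, and since
$\theta_*>1$ when $\kappa>1$.

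\section{The wide band limit}\label{sec:D}

In this section, $\rho$ is given by \eqref{eq:lor}. Let $\tau=2n-1$. By Wick's theorem, the free time ordered
moments of $\tau$ at distinct times $t_1,\dots,t_\ell$ are
\begin{equation}\label{eq:moments}
  \det\big[-2G(t_i-t_j)\big]_{i,j=1}^\ell\,,\qquad\text{with the convention }G(0)=0\,.
\end{equation}

\subsection{Approximation by Ising ferromagnets}

Let $\e=\beta/N$. Consider step functions $\tau:\T\to\{\pm1\}$ whose jumps lie in $\e\Z$, and let
$q_x=\frac12(\tau(x+)-\tau(x-))$. Put $D(x)=\frac\beta\pi\sin\frac{\pi x}\beta$. If $\tau$ has $2k$ jumps,
we give it the weight
\[
  w_N(\tau)=\Big(\frac{\Gamma\e^2}\pi\Big)^k\prod_{0\le x<y<\beta}D(y-x)^{q_xq_y}\,.
\]

\begin{lemma}\label{lm:ising}
Fix $\beta$. For large $N$, $w_N$ is the Boltzmann weight of an Ising ferromagnet with pair interactions and
no field. As $N\to\infty$, its moments at distinct times converge to \eqref{eq:moments}.
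\end{lemma}

\begin{proof}
Let $\phi(x)=\log|D(x)|$ for $x\ne0$, and $\phi(0)=\log(\Gamma\e^2/\pi)$. Then
$\log w_N=\frac12\sum_{x,y}q_xq_y\phi(x-y)$. Summing by parts, we see that two spins at distance $r$ are
coupled by $\frac14(2\phi(r)-\phi(r+\e)-\phi(r-\e))$. For nearest neighbors, this is positive when $\e$ is small.
For all other pairs, it is positive because $\log\sin$ is concave.

{\em Step 1: A determinant formula.}
Let $\Theta=\{t_1,\dots,t_\ell\}\subset[0,\beta)$, where a time that falls on the lattice is moved slightly to the
right. For lattice points $x,y\in[0,\beta)$, define the matrices
\[
  \sC(x,y)=\frac{\Gamma\e}{\pi D(y-x)}\quad(x\ne y)\,,\qquad\sC(x,x)=0\,,\qquad
  \sC_\xi=(1+\xi)\,\sC\,(1-\xi)\,,
\]
where $\xi$ is a diagonal matrix of independent uniform signs. Let $\sg_\Theta$ be the operator with kernel
$\frac12\sgn(y-x)$ on the union of $\Theta$, with counting measure, and the lattice, with mass $\e$ per site.
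We write $\sg=\sg_\emptyset$. In block form, let
\[
  M_\Theta=\diag(0,1)+\sg_\Theta\diag(1,\sC_\xi)\,.
\]
We claim that
\begin{equation}\label{eq:det}
  \sum_\tau w_N(\tau)\prod_{i=1}^\ell\big(-\tfrac12\tau(t_i)\big)=2\,\E\det M_\Theta\,.
\end{equation}
By the Cauchy--Binet formula, $\det M_\Theta$ is the sum, over lattice sets $I,I'$ of equal size $k$, of
\[
  \e^k\det\big[\tfrac12\sgn(y-x)\big]_{y\in\Theta\cup I',\,x\in\Theta\cup I}\;
  \det[\sC_\xi(x,y)]_{x\in I,\,y\in I'}\,.
\]
The second determinant vanishes unless $I$ and $I'$ are disjoint. In that case its mean is the corresponding minor of
$\sC$. The first determinant is given by Wick's theorem for one fermion mode of energy zero, created at $I$ and
annihilated at $I'$. For $k\ge1$, it vanishes unless $I$ and $I'$ interlace. If they do, it equals
$\pm\frac12\prod_i(-\frac12\tau(t_i))$, where $\tau$ jumps up at $I$ and down at $I'$. The sign is $+$ if the first
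jump is upward, and $(-1)^k$ otherwise. By Cauchy's determinant formula, the minor of $\sC$ has the same sign, and
its modulus is $\e^{-k}w_N(\tau)$. The term $k=0$ accounts for the two constant paths. This proves \eqref{eq:det}.

{\em Step 2: The limit.}
We regard lattice sequences as step functions in $L^2(0,\beta)$. The identity
\[
  \sum_{r=1}^{N-1}\frac{e^{i(2l+1)\pi r/N}}{\sin(\pi r/N)}=i\,(N-2l-1)\,,\qquad0\le l<N\,,
\]
shows that $\|\sC\|\le\Gamma$, and that $\sC$ converges strongly to the multiplier $\sC_\infty=i\Gamma\sgn\omega$ on
antiperiodic functions. Thus $\|\sC_\xi\|\le4\Gamma$. A matrix element of $\sC_\xi$ between two bounded functions has the
corresponding element of $\sC$ as its mean, and its variance is $O(\e)$. Moreover, $\sg_\Theta$ converges in Hilbert--Schmidt
norm to the operator with the same kernel on $\C^\ell\oplus L^2(0,\beta)$.

The regularized determinant ${\det}_2(1+K)=e^{-\Tr K}\det(1+K)$ is bounded and uniformly continuous on
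Hilbert--Schmidt bounded sets \cite[Theorem 9.2]{trace}. If $\sg_\Theta$ is replaced by a fixed kernel of finite rank built from
bounded functions, then ${\det}_2M_\Theta$ is a continuous function of finitely many matrix elements of $\sC_\xi$.
By approximation, ${\det}_2M_\Theta$ is bounded, and converges in probability to the value obtained with
$\sC_\infty$ and the limiting kernel.

Next, $\Tr(M_\Theta-1)=\Tr(\sg\sC)+Q-\ell$, where $Q=\Tr\sg(\sC_\xi-\sC)$ has mean zero. Changing one sign changes $Q$ by
$O(\e\log N)$. The bounded differences inequality gives $\E e^{\pm2Q}\le\exp(CN\e^2\log^2N)\to1$, so that
$e^Q\to1$ in $L^1$. The factor $e^{\Tr(\sg\sC)}$ cancels when we divide \eqref{eq:det} by its value for
$\Theta=\emptyset$.

The limit $\sg_\infty$ of $\sg$ is the multiplier $1/(i\omega)$, so $1+\sg_\infty\sC_\infty=1+\Gamma/|\omega|$ is invertible.
By the Schur complement formula, the quotient converges to $\det[G'(t_i,t_j)]$, where
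\[
  G'=\sg_\infty-\sg_\infty\sC_\infty(1+\sg_\infty\sC_\infty)^{-1}\sg_\infty
  =\frac1{i\omega+i\Gamma\sgn\omega}\,.
\]
The kernel of $G'-\sg_\infty$ is continuous and odd, so $G'$ vanishes on the diagonal. By \eqref{eq:lor},
$G'(t_i,t_j)=G(t_i-t_j)$.
\end{proof}

\subsection{Correlation inequalities}

Let $\tau_j=2n_j-1$, so that $V=-\frac U4\tau_1\tau_2$. For an arc $\Lambda\subset\T$, let $\bra\,\cdot\,\ket_\Lambda$ denote the time ordered
expectation in which the interaction acts only at times in $\Lambda$. Define
\[
  \Phi_\Lambda(x,y)=\big\bra\tau_1(x)\big(\tau_1(y)+\tau_2(y)\big)\big\ket_\Lambda\,.
\]
This function is symmetric, and
\[
  \Phi_\emptyset(x,y)=4\,G(x-y)^2\,,\qquad\Phi_\T(x,y)=8\,\cS(x-y)\,.
\]

\begin{lemma}\label{lm:simon}
If $\Lambda\subset\Lambda'$, then
\begin{equation}\label{eq:simon}
  0\le\Phi_{\Lambda'}(x,z)-\Phi_\Lambda(x,z)\le\frac U2\int_{\Lambda'\setminus\Lambda}\Phi_\Lambda(x,y)\,\Phi_{\Lambda'}(y,z)\,dy\,.
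\end{equation}
\end{lemma}

\begin{proof}
Take two copies of the chain of Lemma \ref{lm:ising}, and join them by rungs of strength $U\e/4$ at the sites in
$\Lambda$. This is an Ising ferromagnet. Expanding in $U$, and using Lemma \ref{lm:ising} with dominated convergence,
we see that its two-point functions converge to those of $\bra\,\cdot\,\ket_\Lambda$. It thus suffices to treat
the ladder.

The first inequality is Griffiths' theorem \cite{gri}, by which correlations of a ferromagnet are nonnegative and increase
with the couplings. For the second, we use the Simon--Lieb inequality \cite{sim,lieb2} in its edge form \cite{dct}.
For a finite ferromagnet with pair couplings $K_{pw}$, a set $\Sigma$ of sites, $x\in\Sigma$, and $z'\notin\Sigma$, it states that
\[
  \bra\tau_x\tau_{z'}\ket\le\sum_{p\in\Sigma,\,w\notin\Sigma}\tanh(K_{pw})\,\bra\tau_x\tau_p\ket_\Sigma\,\bra\tau_w\tau_{z'}\ket\,,
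\]
where $\bra\,\cdot\,\ket_\Sigma$ retains only the couplings within $\Sigma$.

Replace each rung $\{p,p'\}$ in $\Lambda'\setminus\Lambda$ by two edges through a new site $w$, each of strength
$K$, where $\tanh^2K=\tanh(U\e/4)$. This does not change the law of the original spins. Attach a new site $z'$ to $z$ by a single
edge, and let $\Sigma$ be the set of original sites. The conditional mean of $\tau_w$ is
$\frac12\tanh(2K)(\tau_p+\tau_{p'})$, and $\frac12\tanh2K\le\tanh K$. After dividing by the hyperbolic tangent of the coupling
between $z$ and $z'$, we obtain
\[
  \bra\tau_x\tau_z\ket_{\Lambda'}\le\bra\tau_x\tau_z\ket_\Lambda
  +\frac{U\e}4\sum_{\{p,p'\}}\bra\tau_x(\tau_p+\tau_{p'})\ket_\Lambda\,\bra(\tau_p+\tau_{p'})\tau_z\ket_{\Lambda'}\,.
\]
We sum over the two spins $z$ at a given time, and let $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}, part D}

By Lemma \ref{lm:simon}, $\cS\ge\frac12G^2$. The lower bound follows from \eqref{eq:G}.

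For the upper bound, write $\Phi=8\cS$. By part {\em B}, there is $\theta\in(0,1)$ with
$\Phi(x)\le C(1+|x|_\beta)^{-\theta}$. Let $L\ge2$, $\beta>4L$, and $\Lambda=[-L,L]$. Define
\[
  \psi(y)=\Phi_\Lambda(0,y)\,,\qquad k(y)=\tfrac U2\,\psi(y)\,\mathbf 1_{y\notin\Lambda}\,.
\]
We apply Lemma \ref{lm:simon} to $\emptyset\subset\Lambda$, and use $\Phi_\Lambda\le\Phi_\T$. This gives
\begin{equation}\label{eq:psi}
  \psi(y)\le4\,G(y)^2+2U\int_{-L}^LG(y-x)^2\,\Phi(x)\,dx\,.
\end{equation}
Integrating over $y\notin\Lambda$ with \eqref{eq:G}, we find
\[
  \int_\T k\le\frac CL+C\int_{-L}^L\frac{dx}{(1+|x|)^\theta\,(1+L-|x|)}\le C\,L^{-\theta}\log L\,,
\]
where $C$ does not depend on $L$ or $\beta$. We fix $L$ so that the right side is at most $\frac12$.
Then \eqref{eq:psi} shows that $\psi(y)$ and $k(y)$ are bounded by $C(1+|y|_\beta)^{-2}$.

Lemma \ref{lm:simon}, applied to $\Lambda\subset\T$, gives $\Phi\le\psi+k*\Phi$. Since $\Phi$ is bounded, iteration yields
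$\Phi\le\sum_{n\ge0}k^{*n}*\psi$. In the $n$-th term, evaluated at $t$, one of the $n+1$ displacements has length at least
$|t|_\beta/(n+1)$. We bound that factor pointwise, and integrate the others. The result is
\[
  \Phi(t)\le C\sum_{n\ge0}(n+1)^3\,2^{-n}\,(1+|t|_\beta)^{-2}\le C\,(1+|t|_\beta)^{-2}\,.
\]
For $\beta\le4L$, the same bound follows from $\cS\le\frac14$. This completes the proof of
Theorem \ref{thm:main}.\qed

\end{document}
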